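\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\brak}[1]{\left\langle #1 \right\rangle}
\newcommand{\vv}{\brak{v}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\fin}{f_{\rm in}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
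\numberwithin{equation}{section}

\title[The Coulomb logarithm and the Landau equation]{On the Coulomb Logarithm and Global Regularity\\ for the Inhomogeneous Landau Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the inhomogeneous Landau equation with Coulomb potential in three space dimensions, keeping the dependence of the Coulomb logarithm on the relative velocity and on the local density. We prove that it does not blow up: every positive Schwartz initial datum on the torus generates a unique global smooth solution. No smallness or symmetry is assumed. To our knowledge, this is the first large-data global regularity theorem in three space dimensions for a Landau equation with classical statistics and collisions that are local in space.

The main step is an unconditional pointwise bound on the solution, which rules out both kinetic and hydrodynamic implosions. We obtain it by combining the diffusion along spheres generated by the collision operator with Serre's compensated integrability. The equation in which the logarithm is frozen to a constant is a formal limit of ours, and its global regularity remains open.
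\end{abstract}

\maketitle

\section{Introduction}

The Landau equation describes the effect of Coulomb collisions on the phase space density $f(t,x,v)\geq0$ of a plasma. We pose it on the torus:
\begin{equation}\label{eq:landau}
    (\partial_t + v\cdot\nabla_x) f = Q(f) \qquad\text{for } (t,x,v)\in\R^+\times\T^3\times\R^3 .
\end{equation}
Write $f_*=f(t,x,v_*)$, $z=v-v_*$, $r=|z|$, and $\Pi = \Id - z\otimes z/r^2$, and let $\rho(t,x)=\int f\dd v$ be the mass density. The collision operator is
\begin{equation}\label{eq:Q}
    Q(f) = \nabla_v\cdot\int \psi(\rho,r)\,\Pi\,\big(f_*\nabla_v f - f\nabla_{v_*}f_*\big)\dd v_*,
    \qquad
    \psi(\rho,r) = \frac{\alpha}{r}\,\log\Big(1+\frac{r^4}{\kappa\rho}\Big),
\end{equation}
where $\alpha,\kappa>0$ are arbitrary constants. The factor $1/r$ is the Coulomb kernel. The other factor is the \emph{Coulomb logarithm}, which records the screening of the interaction by the plasma; we recall its origin in Section~\ref{sec:log}. The operator conserves mass, momentum, and energy, satisfies the $H$-theorem, and vanishes on Maxwellians. Its divergence and non-divergence forms are
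\begin{equation*}
    Q(f) = \nabla_v\cdot(A\nabla_v f - bf) = \Tr(AD_v^2f)+cf,
\end{equation*}
where $b=\nabla_v\cdot A$ and $c=-\nabla_v\cdot b$. Explicitly,
\begin{equation}\label{eq:coefficients}
    A = \int\psi\,\Pi f_*\dd v_*,\qquad
    b = -2\int\psi\,\frac{z}{r^2}f_*\dd v_*,\qquad
    c = \int\frac{8\alpha r}{\kappa\rho+r^4}f_*\dd v_* .
\end{equation}
In the mathematical literature the logarithm is usually replaced by a constant, so that $\psi=1/(8\pi r)$. We call this the \emph{frozen} equation. It is the formal limit of \eqref{eq:landau} as $\kappa\to0$ with $8\pi\alpha\log(1/\kappa)=1$.

Whether Coulomb collisions and free transport can together produce a singularity is a central question of kinetic theory. For the frozen equation, global smooth solutions are known in the homogeneous case \cite{GuillenSilvestre} and in perturbative regimes, such as near equilibrium \cite{Guo}. For general data, one has renormalized solutions \cite{Villani} and local smooth solutions \cite{HST}. The latter persist under conditions on the mass density and on an $L^p$-norm in $v$ \cite{HendersonSnelson,HST,SnelsonSolomon}. Golding and Henderson \cite{GH} showed that it is enough to have $\int_0^T\norm{f}_{L^\infty}\dd t<\infty$; see also the extension with Silvestre \cite{GHS}. Their result excludes singularities caused by a loss of decay in $v$ alone, which they call \emph{tail fattening}. Such singularities do occur for very hard potentials \cite{BCGJVY}. It leaves open a kinetic implosion, in which $f$ itself becomes unbounded.

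We know of two models of Landau type with global smooth solutions for large data in three space dimensions. In the fuzzy Landau equation \cite{Fuzzy}, collisions are delocalized in $x$. In the Landau--Fermi--Dirac equation \cite{GH_LFD}, Pauli exclusion provides the missing bound on $f$. Neither mechanism is present in \eqref{eq:landau}. We show that the Coulomb logarithm is nevertheless enough to prevent every singularity.

\subsection{Main results}

By a \emph{Schwartz solution} on a time interval $I$, we mean a positive function $f\in C^\infty(I;\cS(\T^3\times\R^3))$ that solves \eqref{eq:landau}--\eqref{eq:Q}.

\begin{theorem}\label{thm:main}
    Fix any $\alpha,\kappa>0$ and any positive $\fin\in\cS(\T^3\times\R^3)$. Then there is a unique Schwartz solution $f$ on $[0,\infty)$ with $f(0)=\fin$.
\end{theorem}

The theorem rests on the following estimate, which assumes nothing about the hydrodynamic quantities of the solution.

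\begin{proposition}\label{prop:upper_bound}
    For every $m\geq0$ there is an $n$ with the following property. Any Schwartz solution on $[0,T']$, with $T'\leq T$, satisfies
    \begin{equation*}
        f(t,x,v)\leq C\vv^{-m},
    \end{equation*}
    where $C$ depends only on $m$, $T$, $\alpha$, $\kappa$, and $\norm{\fin}_{L^\infty_n}$.
\end{proposition}

In particular, the mass and energy densities are bounded on bounded time intervals. The maximum principle does not give this. The reaction coefficient $c$ can be as large as $\rho^{1/4}$, and the diffusion matrix as large as $\rho^{3/4}$, while the conservation laws only place $\rho$ in $L^1_x$.

\begin{remark}
    Theorem~\ref{thm:main} does not settle the regularity problem for the frozen equation, because our constants degenerate as $\kappa\to0$. It also does not cover a Debye length computed from the local temperature of $f$, and it gives no bound that is uniform in time.
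\end{remark}

Let us describe the proof of Proposition~\ref{prop:upper_bound}. The difficulty is to show that fast particles cannot collide too often. At each $(t,x)$ there are two possibilities. If the velocities lie close to a plane, then collisions, which act by diffusion along spheres, dissipate strongly. If they do not, then the tensor $\int(1,v)\otimes(1,v)f\dd v$ has a large determinant, and Serre's compensated integrability \cite{Serre1,Serre2} shows that this is rare in space-time. We apply this alternative to three different densities:
\begin{enumerate}
    \item to $f$, which shows that if $f\leq e^L$, then the $k$-th moment of $f$ is $O(L^{6k/7})$;
    \item to $f^p$, which shows that the $L^p$-norms are at most $\exp(CL^{7/8})$;
    \item to truncations of $f$, which bounds $\norm{f}_{L^\infty}$ by a power of a weighted $L^q$-norm.
\end{enumerate}
Together these give $L\leq CL^{7/8}$. None of the three steps needs a lower bound on the mass density.

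The idea of pairing a dispersive estimate with dissipation comes from one space dimension. There, Cercignani \cite{Cercignani} used the entropy dissipation to compensate for the degeneracy of Bony's functional \cite{Bony}. Unconditional pointwise bounds for the hard-sphere Boltzmann equation in one space dimension were recently obtained by Zhu \cite{Zhu}. Serre \cite{Serre1} observed that his inequality is a multi-dimensional version of Bony's estimate and applied it to the Boltzmann equation. The favorable sign of slow scatterers is classical in moment estimates \cite{DesvillettesVillani} and is central in \cite{GHS}. The use of truncations of $\vv^mf$ follows \cite{GH}.

\subsection{Organization}

Section~\ref{sec:log} recalls where the logarithm comes from and explains heuristically why it obstructs implosions. In Section~\ref{sec:global}, we deduce Theorem~\ref{thm:main} from Proposition~\ref{prop:upper_bound} and a continuation theorem. Section~\ref{sec:tools} contains the coefficient bounds and the two inequalities behind the alternative above. We prove Proposition~\ref{prop:upper_bound} in Section~\ref{sec:main} and the continuation theorem in Section~\ref{sec:continuation}.

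\subsection{Notation}

We write $\vv=(1+|v|^2)^{1/2}$, $\norm{f}_{L^p_m}=\norm{\vv^mf}_{L^p_{x,v}}$, and $\norm{f}_{H^s_m}^2=\sum_{|\gamma|\leq s}\|\partial_{x,v}^\gamma f\|^2_{L^2_m}$. We set $\cT=\partial_t+v\cdot\nabla_x$, and $\nabla$ and $D^2$ act on $v$. For a pair of velocities, $V=\max(\vv,\brak{v_*})$, so that $r\leq2V$. The notation $X\lesssim Y$ means $X\leq CY$, and $X\asymp Y$ means $X\lesssim Y\lesssim X$. The values of $\alpha$ and $\kappa$ only affect the constants in the proofs, so we take $\alpha=\kappa=1$ from now on.

\section{The Coulomb Logarithm and Possible Implosion Singularities}\label{sec:log}

This section is heuristic and is not used in the proofs.

\subsection{The origin of the kernel}

The Landau kernel is proportional to $r^3$ times the momentum transfer cross section. For Rutherford scattering with impact parameters up to $b_{\max}$, this cross section equals
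\begin{equation*}
    2\pi b_{\min}^2\log(1+\Lambda^2),\qquad \Lambda = b_{\max}/b_{\min},
\end{equation*}
where $b_{\min}\propto r^{-2}$ is the impact parameter of a deflection by a right angle \cite{Chandrasekhar,Spitzer}. For ions screened by quasi-neutral electrons at a given temperature, $b_{\max}$ is the Debye length, which is proportional to $\rho^{-1/2}$. Hence $\Lambda^2\propto r^4/\rho$, as in \eqref{eq:Q}. The same dependence appears in Bethe's logarithm for fast particles \cite{Bethe}. There, the lower cutoff is the de Broglie length, proportional to $1/r$, and the upper cutoff is $r/\omega_p$, with $\omega_p^2\propto\rho$. See \cite{Krommes} for a survey.

\subsection{Scaling}

Consider a concentration of amplitude $F$ and velocity spread $U$, so that $\rho\sim FU^3$. For the frozen equation, its collision frequency is $F$ and its mean free path is $U/F$. A self-similar kinetic implosion requires this length to tend to zero. However,
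\begin{equation*}
    \Lambda^2\sim U^4/\rho\sim U/F .
\end{equation*}
Such an implosion therefore leaves the regime $\Lambda\gg1$ in which it is legitimate to freeze the logarithm. For \eqref{eq:landau}, the collision frequency is instead $F\log(1+U/F)\leq U$. A singularity can then form only if $F$ and $U$ become infinite together. This scenario is consistent with the scaling symmetry
\begin{equation*}
    f(t,x,v)\mapsto \mu f(\mu t,x,v/\mu),
\end{equation*}
which multiplies the total energy by $\mu^6$. The energy is thus subcritical, and the task is to turn this fact into a pointwise estimate. Some global information must be used. Indeed, on $\R^3_x$, the local Maxwellian $\exp(|v|^2-|x-tv|^2)$ solves \eqref{eq:landau} for $t<-1$ and implodes at $t=-1$.

\section{Global Regularity: Theorem~\ref{thm:main}}\label{sec:global}

We use the following analogue of the local theory for the frozen equation. It is proved in Section~\ref{sec:continuation}.

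\begin{theorem}\label{thm:continuation}
    For any positive $\fin\in\cS(\T^3\times\R^3)$, there is a unique Schwartz solution with $f(0)=\fin$ on a maximal interval $[0,T_*)$, with $T_*>0$. If $T_*<\infty$, then $\sup_{t<T_*}\norm{f(t)}_{L^\infty_m}=\infty$ for some $m$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Suppose that $T_*<\infty$. Apply Proposition~\ref{prop:upper_bound} with $T=T_*$ and any $T'<T_*$. Every norm $\norm{f(t)}_{L^\infty_m}$ is then bounded on $[0,T_*)$, which contradicts Theorem~\ref{thm:continuation}.
\end{proof}

\section{Coefficient Bounds and Compensated Integrability}\label{sec:tools}

\subsection{The collision operator}

Since $\log(1+s)\leq s^\vartheta/\vartheta$, we have
\begin{equation}\label{eq:psi}
    \psi\leq\vartheta^{-1}r^{4\vartheta-1}\rho^{-\vartheta}\qquad\text{for }0<\vartheta\leq1 .
\end{equation}
In particular, $\psi\leq r^3/\rho$. Using $s/(1+s)\leq\log(1+s)$, and then \eqref{eq:psi} with $\vartheta=\frac14,\frac12,\frac34$, we find
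\begin{equation}\label{eq:Abc}
    0\leq c\leq8\int\frac{\psi}{r^2}f_*\dd v_*
    \qquad\text{and}\qquad
    \Tr A+|b|+c\lesssim1+\rho .
\end{equation}
Define $\cL\varphi=\Tr(AD^2\varphi)+2b\cdot\nabla\varphi$. For a Schwartz solution, a function $\beta\in C^2([0,\infty))$ with $\beta(0)=0$, and a smooth weight $\varphi(v)$ whose derivatives grow at most polynomially, two integrations by parts give
\begin{equation}\label{eq:weak}
    \int\varphi\,\cT\beta(f)\dd v
    =\int\beta(f)\,\cL\varphi\dd v
    +\int\varphi\,\Big[\big(f\beta'(f)-\beta(f)\big)c-\beta''(f)\,\nabla f\cdot A\nabla f\Big]\dd v .
\end{equation}

\begin{lemma}\label{lem:L}
    {\rm(i)} If $j\geq2$, $|\nabla\varphi(v)|\leq\vv^{j-1}$, and $|D^2\varphi(v)|\leq\vv^{j-2}$, then
    \begin{equation*}
        |\cL\varphi(v)|\lesssim\rho^{-1/3}\int\psi^{2/3}V^{j-1}f_*\dd v_* .
    \end{equation*}
    {\rm(ii)} If $\phi=(R^2+|v|^2)^{k/2}$ with $R\geq 1$ and $k\geq4$, then
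    \begin{equation*}
        \frac{\cL\phi}{\phi}\leq\int\Big[-\frac{2k}{r^2}\,\frac{|v|^2-|v_*|^2}{R^2+|v|^2}+k^2\,\frac{\min(|v|,|v_*|)^2}{(R^2+|v|^2)^2}\Big]\psi f_*\dd v_* .
    \end{equation*}
\end{lemma}

\begin{proof}
    Since $\psi\leq r^3/\rho$, we have $\psi/r\leq\psi^{2/3}\rho^{-1/3}$ and $\psi\leq2V\psi^{2/3}\rho^{-1/3}$. This gives (i). For (ii), we compute
    \begin{equation*}
        \frac{\cL\phi}{\phi}=\int\Big[\frac{k}{R^2+|v|^2}\Big(2-\frac{4z\cdot v}{r^2}\Big)+\frac{k(k-2)\,v\cdot\Pi v}{(R^2+|v|^2)^2}\Big]\psi f_*\dd v_*,
    \end{equation*}
    and use $2z\cdot v=r^2+|v|^2-|v_*|^2$ and $v\cdot\Pi v=v_*\cdot\Pi v_*$.
\end{proof}

\subsection{Concentration near a plane}

For a fixed $v_*$, the quantity $\Pi\nabla u$ is the tangential gradient of $u$ on the spheres centered at $v_*$. Let $S_r$ be a sphere of radius $r$. A \emph{zone} is the part of $S_r$ between two parallel planes. Its \emph{width} is the length of its intersection with a meridian.

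\begin{lemma}\label{lem:zone}
    There is a universal $c_0>0$ such that, if $Z\subset S_r$ is a zone of width at most $\delta\leq c_0r$, then
    \begin{equation*}
        \int_{S_r}u^2\lesssim\delta^2\int_{S_r}|\Pi\nabla u|^2+\int_{S_r\setminus Z}u^2 .
    \end{equation*}
\end{lemma}

\begin{proof}
    Let $\mathcal B$ be a geodesic disc of radius $K\delta\leq r$. Every parallel meets $\mathcal B$ in a set of length at most $2\pi K\delta$, so the coarea formula gives $|Z\cap\mathcal B|\leq2\pi K\delta^2$. If $K$ is a large universal constant, this is at most $|\mathcal B|/2$. The Poincar\'e inequality then yields
    \begin{equation*}
        \int_{\mathcal B}u^2\lesssim\delta^2\int_{\mathcal B}|\Pi\nabla u|^2+\int_{\mathcal B\setminus Z}u^2 .
    \end{equation*}
    We conclude by averaging over the center of $\mathcal B$.
\end{proof}

We use two kinds of zones, both cut out by planes at distance $2h$ from each other. If the planes are symmetric about the center and $h\leq r$, the width is at most $\pi h$. In any position, the width is at most $\pi\sqrt{hr}$. The latter holds because $|\cos s-\cos s'|\geq2\sin^2\frac{s-s'}2\geq\frac2{\pi^2}(s-s')^2$ for $s,s'\in[0,\pi]$.

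\subsection{Spreading in all directions}

Let $g(v)\geq0$ have compact support, mass $\rho_g>0$, and mean velocity $\bar v$. Let $\theta_1\geq\theta_2\geq\theta_3$ be the eigenvalues of the covariance matrix of $g/\rho_g$. Let $e$ be a unit eigenvector for $\theta_3$, and put $\ell(v)=(v-\bar v)\cdot e$. We measure the distance of $g$ from being planar by
\begin{equation*}
    J[g]=\det\int(1,v)\otimes(1,v)\,g\dd v=\rho_g^4\,\theta_1\theta_2\theta_3 ,
\end{equation*}
with $J[0]=0$. H\"older's inequality gives, for every $h>0$,
\begin{align}
    \int_{\{|\ell|>h\}}g\dd v&\leq h^{-3/2}\rho_g\theta_3^{3/4}\leq h^{-3/2}J[g]^{1/4},\label{eq:J1}\\
    \iint r^{2/3}|z\cdot e|^{4/3}gg_*\dd v\dd v_*&\lesssim\rho_g^2\,\theta_1^{1/3}\theta_3^{2/3}\leq\rho_g^{2/3}J[g]^{1/3}.\label{eq:J2}
\end{align}
To control $J$ in space-time, we use the following result.

\begin{theorem}[Serre \cite{Serre1,Serre2}]\label{thm:serre}
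    Let $S$ be an integrable, compactly supported field of symmetric nonnegative $4\times4$ matrices on $\R^4$. If its row-wise divergence is a finite measure, then
    \begin{equation*}
        \int_{\R^4}(\det S)^{1/3}\lesssim\norm{\operatorname{Div}S}_{\mathcal M}^{4/3}.
    \end{equation*}
\end{theorem}

\begin{lemma}\label{lem:serre}
    Let $U\geq1$, and let $g\geq0$ be a Lipschitz function on $[0,t]\times\T^3\times\R^3$ that vanishes for $|v|\geq U$. Define
    \begin{equation*}
        \mu(s)=\iint g(s)\dd v\dd x,\qquad
        \bar\mu=\sup_{[0,t]}\mu,\qquad
        \sigma(s)=\int\Big|\int\Big(1,\frac vU\Big)\cT g(s)\dd v\Big|\dd x .
    \end{equation*}
    Then
    \begin{equation}\label{eq:serre_sharp}
        \int_0^t\!\!\int J[g]^{1/3}\dd x\dd s\lesssim U\bar\mu^{1/3}\Big(\mu(0)+U\int_0^t\mu+\int_0^t\sigma\Big).
    \end{equation}
    In particular, if $t\leq T$, then
    \begin{equation}\label{eq:serre_crude}
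        \big\|J[g]^{1/4}\big\|_{L^{4/3}([0,t]\times\T^3)}\leq C(T)\,U^{3/2}\Big(\bar\mu+\int_0^t\sigma\Big).
    \end{equation}
\end{lemma}

\begin{proof}
    Let $I\subset[0,t]$ be an interval of length at most $1/U$. Fix a nonnegative $\chi\in C_c^\infty(\R^3)$ that equals $1$ on a period cell. We apply Theorem~\ref{thm:serre}, in the variables $(Us,x)$, to
    \begin{equation*}
        S=\1_I(s)\,\chi(x)\int\Big(1,\frac vU\Big)\otimes\Big(1,\frac vU\Big)g\dd v .
    \end{equation*}
    The endpoints of $I$ and the gradient of $\chi$ contribute at most $C\sup_I\mu$ to $\norm{\operatorname{Div}S}_{\mathcal M}$. The remaining term contributes at most $C\int_I\sigma$. On the period cell and for $s\in I$, we have $\det S=U^{-6}J[g]$. Therefore
    \begin{equation}\label{eq:window}
        \int_I\!\int J[g]^{1/3}\dd x\dd s\lesssim U\Big(\sup_I\mu+\int_I\sigma\Big)^{4/3}.
    \end{equation}

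    We may assume that $\bar\mu>0$. Starting from $t$ and moving backward, divide $[0,t]$ into intervals $I$ that are maximal subject to $|I|\leq1/U$ and $\int_I\sigma\leq\bar\mu$. On each of them, the right side of \eqref{eq:window} is at most $CU\bar\mu^{1/3}(\sup_I\mu+\int_I\sigma)$. Since $|\mu'|\leq\sigma$, we can bound $\sup_I\mu$ in each of three cases. If $|I|=1/U$, then $\sup_I\mu\leq U\int_I\mu+\int_I\sigma$. If $\int_I\sigma=\bar\mu$, then $\sup_I\mu\leq\int_I\sigma$. Otherwise $0\in I$, and $\sup_I\mu\leq\mu(0)+\int_I\sigma$. Summing over the intervals gives \eqref{eq:serre_sharp}, and \eqref{eq:serre_crude} follows.
\end{proof}

\section{Main Computation}\label{sec:main}

Throughout this section, $f$ is a Schwartz solution on $[0,T']$ with $T'\leq T$, and $L\geq1$ is any number such that
\begin{equation*}
    f\leq e^L\qquad\text{on }[0,T']\times\T^3\times\R^3 .
\end{equation*}
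Constants may depend on $T$, on the exponents $k$, $p$, $m$ below, and on a weighted $L^\infty$-norm of $\fin$. They never depend on $L$ or $T'$. We use without comment that the total mass and energy are conserved. Proposition~\ref{prop:upper_bound} follows from three estimates.

\begin{lemma}\label{lem:moments}
    For every $k\geq4$, we have $\sup_t\norm{f(t)}_{L^1_k}\lesssim L^{6k/7}$.
\end{lemma}

\begin{lemma}\label{lem:Lp}
    For every $p\geq2$, we have $\sup_t\norm{f(t)}_{L^p}\leq\exp(CL^{7/8})$.
\end{lemma}

\begin{lemma}\label{lem:Linfty}
    For every $m\geq0$, there are finite $q\geq2$ and $n\geq 2$ such that
    \begin{equation*}
        \sup_t\norm{f(t)}_{L^\infty_m}\lesssim\Big(2+\sup_t\norm{f(t)}_{L^q_n}\Big)^C .
    \end{equation*}
\end{lemma}

We first show that they imply the proposition, and then prove them in order.

\subsection{Proof of Proposition~\ref{prop:upper_bound}}

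By the Cauchy--Schwarz inequality and Lemmas~\ref{lem:moments} and~\ref{lem:Lp},
\begin{equation*}
    \norm{f}_{L^q_n}^{2q}\leq\norm{f}_{L^1_{2nq}}\norm{f}_{L^{2q-1}}^{2q-1}\leq\exp(CL^{7/8}).
\end{equation*}
Lemma~\ref{lem:Linfty} then gives, for every $m$,
\begin{equation}\label{eq:closing}
    \sup_t\norm{f(t)}_{L^\infty_m}\leq\exp(C_mL^{7/8}).
\end{equation}
Choose $L=\max(1,\log\sup f)$, which is finite because $f$ is a Schwartz solution. Taking $m=0$ in \eqref{eq:closing} shows that $L\leq\max(1,C_0^8)$. Inserting this bound in \eqref{eq:closing} finishes the proof. \qed

\subsection{Moments: proof of Lemma~\ref{lem:moments}}

Set $\eta=1/(4\sqrt k)$ and $V_-=\min(\vv,\brak{v_*})$. Define
\begin{gather*}
    M=\iint\vv^kf\dd v\dd x,\qquad
    \cD=\iint\vv^{k-3/2}\,\nabla\sqrt f\cdot A\nabla\sqrt f\dd v\dd x,\\
    G=\iiint\psi V^{k-2}ff_*\dd v\dd v_*\dd x,\qquad
    B=\iiint_{\{V_-\geq\eta V\}}\psi V^{k-2}ff_*\dd v\dd v_*\dd x .
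\end{gather*}
The quantity $B$ counts collisions between particles of comparable speeds. We repeatedly use the elementary bound
\begin{equation}\label{eq:normalized}
    \iiint\frac{V^j}{\rho}\,ff_*\dd v\dd v_*\dd x\leq2\iint\vv^jf\dd v\dd x\qquad\text{for }j\geq0 .
\end{equation}

\medskip\noindent\textbf{Step 1: The moment inequality.}
Apply \eqref{eq:weak} with $\beta(f)=f$ and Lemma~\ref{lem:L}(ii) with $R=1$, and symmetrize in $(v,v_*)$. This gives
\begin{equation*}
    M'\leq\iiint\Big[-\frac{k}{r^2}(V^2-V_-^2)(V^{k-2}-V_-^{k-2})+k^2V_-^2V^{k-4}\Big]\psi ff_*\dd v\dd v_*\dd x .
\end{equation*}
The bracket is always at most $k^2V^{k-2}$. When $V_-\leq\eta V$, it is at most $(-\frac{9k}{64}+\frac k{16})V^{k-2}\leq-\frac14V^{k-2}$. Hence
\begin{equation}\label{eq:povzner}
    M'+\tfrac14G\lesssim B .
\end{equation}

\medskip\noindent\textbf{Step 2: A weighted entropy inequality.}
Let $\phi=\vv^{k-3/2}$. Taking $\beta(s)=s\log s$ in \eqref{eq:weak} yields
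\begin{equation}\label{eq:entropy}
    \Big[\iint\phi f\log f\dd v\dd x\Big]_0^t+4\int_0^t\cD=\int_0^t\!\!\iint\big(f\log f\,\cL\phi+c\,\phi f\big)\dd v\dd x\dd s .
\end{equation}
To justify this, use $\beta_\delta(s)=(s+\delta)\log(s+\delta)-\delta\log\delta$ and let $\delta\to0$. The dissipation converges monotonically. The other terms converge because $|\beta_\delta(s)|\lesssim\sqrt s+s^2$ and $0\leq s\beta_\delta'-\beta_\delta\leq s$.

By distinguishing whether $f$ exceeds $\vv^{-2k-8}$, we see that
\begin{equation*}
    |f\log f|\lesssim(L+\log\vv)f+\vv^{-k-4}.
\end{equation*}
By \eqref{eq:Abc}, the term $\vv^{-k-4}$ contributes a bounded amount to \eqref{eq:entropy}. Let $\eps>0$. For the boundary terms, we use $(L+\log\vv)\phi\leq\eps\vv^k+C_\eps L^{2k/3}$. For the term with $\cL\phi$, we use Lemma~\ref{lem:L}(i) and Young's inequality:
\begin{equation*}
\begin{aligned}
    (L+\log V)\rho^{-1/3}\psi^{2/3}V^{k-5/2}
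    &\leq\eps\psi V^{k-2}+C_\eps\rho^{-1}(L+\log V)^3V^{k-7/2}\\
    &\leq\eps\psi V^{k-2}+C_\eps\rho^{-1}\big(V^k+L^{6k/7}\big).
\end{aligned}
\end{equation*}
Finally, $c\lesssim\rho^{-1}\int Vf_*\dd v_*$, so that $\iint c\,\phi f\dd v\dd x\lesssim M$ by \eqref{eq:normalized}. Altogether, for every $\eps>0$,
\begin{equation}\label{eq:D_bound}
    \int_0^t\cD\leq\eps\Big(M(t)+\int_0^tG\Big)+C_\eps\Big(L^{6k/7}+\int_0^tM\Big).
\end{equation}

\medskip\noindent\textbf{Step 3: Collisions at comparable speeds.}
Fix a smooth $\zeta$ with $\1_{[\eta,2]}\leq\zeta\leq\1_{[\eta/2,4]}$. For $U\in\{1,2,4,\dots\}$, set
\begin{equation*}
    g_U=\zeta(\vv/U)^2f\qquad\text{and}\qquad\Omega_U=\{v:\eta U/2\leq\vv\leq4U\}.
\end{equation*}
The shells $\Omega_U$ have bounded overlap, and $B\lesssim\sum_UU^{k-2}\iiint\psi\,g_Ug_{U*}$. We claim that, at every $(t,x)$,
\begin{equation}\label{eq:alternative}
    \iint\psi\,g_Ug_{U*}\dd v\dd v_*
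    \lesssim U^{1/2}\int_{\Omega_U}\nabla\sqrt f\cdot A\nabla\sqrt f\dd v+U^2\int_{\Omega_U}f\dd v+U^{2/3}J[g_U]^{1/3}.
\end{equation}

Write $g=g_U$ and $h=U^{1/4}$, and let $e$ be the direction associated with $g$ in Section~\ref{sec:tools}. Pairs with $r\leq\pi h/c_0$ contribute at most $Ch^3\rho_g$, because $\psi\leq r^3/\rho$. For larger $r$, fix $v_*$ and apply Lemma~\ref{lem:zone} to $u=\zeta(\vv/U)\sqrt f$ on the sphere $\{|z|=r\}$, with $Z=\{|z\cdot e|\leq h\}$. Integrating against $\psi g_*\dd r\dd v_*$, we bound the contribution of these pairs by a constant times
\begin{equation*}
    h^2\iint\psi g_*|\Pi\nabla u|^2\dd v\dd v_*+\iint_{\{|z\cdot e|>h\}}\psi\,gg_*\dd v\dd v_* .
\end{equation*}
In the first integral, the derivative of $\sqrt f$ produces the first term on the right of \eqref{eq:alternative}. The derivative of the cutoff produces at most $Ch^2U\int_{\Omega_U}f\dd v$, since $\psi\lesssim U^3/\rho$ on $\Omega_U\times\Omega_U$. In the second integral, \eqref{eq:psi} with $\vartheta=\frac23$ and the bound $\rho\geq\rho_g$ give
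\begin{equation*}
    \psi\,\1_{\{|z\cdot e|>h\}}\lesssim\rho_g^{-2/3}\,Uh^{-4/3}\,r^{2/3}|z\cdot e|^{4/3}.
\end{equation*}
Since $Uh^{-4/3}=U^{2/3}$, the claim follows from \eqref{eq:J2}.

Now apply \eqref{eq:serre_sharp} to $g_U$, with $4U$ in place of $U$, and denote the associated quantities by $\mu_U$ and $\sigma_U$. Conservation of energy gives $\bar\mu_U\lesssim U^{-2}$. Therefore
\begin{equation*}
    U^{k-2}\int_0^t\!\!\int U^{2/3}J[g_U]^{1/3}\dd x\dd s\lesssim U^{k-1}\mu_U(0)+\int_0^tU^k\mu_U+\int_0^tU^{k-1}\sigma_U .
\end{equation*}
Up to a constant, the components of $U^{k-1}(1,v/4U)\zeta(\vv/U)^2$ satisfy the hypothesis of Lemma~\ref{lem:L}(i) with $j=k-1$. They are supported in $\Omega_U$. By \eqref{eq:weak}, Young's inequality, and \eqref{eq:normalized},
\begin{equation*}
    \sum_UU^{k-1}\sigma_U\lesssim\iiint\rho^{-1/3}\psi^{2/3}V^{k-2}ff_*\dd v\dd v_*\dd x\leq\eps G+C_\eps M .
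\end{equation*}
Multiplying \eqref{eq:alternative} by $U^{k-2}$, integrating, and summing over $U$, we arrive at
\begin{equation}\label{eq:B_bound}
    \int_0^tB\leq C\int_0^t\cD+\eps\int_0^tG+C_\eps\Big(1+\int_0^tM\Big),
\end{equation}
for every $\eps>0$, where $C$ does not depend on $\eps$.

\medskip\noindent\textbf{Step 4: Conclusion.}
Integrate \eqref{eq:povzner} and insert \eqref{eq:B_bound} and \eqref{eq:D_bound}. For $\eps$ small, the terms containing $M(t)$ and $G$ are absorbed on the left. We are left with $M(t)\lesssim L^{6k/7}+\int_0^tM$, and Gr\"onwall's inequality finishes the proof. \qed

\subsection{Integrability: proof of Lemma~\ref{lem:Lp}}

Let $R=L^{7/8}$. By increasing $L$, we may assume that $R$ exceeds any given constant. We have $L^{6/7}=R^{48/49}$, so Lemma~\ref{lem:moments} with $k=4900$ shows that very few particles are faster than $R$:
\begin{equation}\label{eq:tail}
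    \sup_t\iint_{\{|v|\geq U\}}f\dd v\dd x\lesssim U^{-100}\qquad\text{for all }U\geq R .
\end{equation}
Set $K=10p$, $\phi=(R^2+|v|^2)^{K/2}$, and $g=\phi f^p$. Define
\begin{gather*}
    N=\iint g\dd v\dd x,\qquad\bar N(t)=\sup_{[0,t]}N,\qquad
    \cD=\iint\phi\,\nabla f^{p/2}\cdot A\nabla f^{p/2}\dd v\dd x,\\
    \cK=\iiint_{\{|v_*|\geq R,\ |v|\leq K|v_*|,\ r\geq1\}}\psi f_*\,g\dd v\dd v_*\dd x .
\end{gather*}

\medskip\noindent\textbf{Step 1: Reduction to fast scatterers.}
By \eqref{eq:weak} with $\beta(s)=s^p$,
\begin{equation*}
    N'+2\cD\leq\iint\Big(\frac{\cL\phi}{\phi}+p\,c\Big)g\dd v\dd x .
\end{equation*}
The factor in parentheses is an integral against $f_*\dd v_*$, and we bound its integrand in three cases.
\begin{itemize}
    \item If $|v|\geq K\max(R,|v_*|)$, the computation in Lemma~\ref{lem:L}(ii) and \eqref{eq:Abc} bound it by $(-K+4+8p)\psi/r^2\leq0$.
    \item If $r\leq(K+1)R$, we use $|\nabla\phi|\lesssim\phi/R$ and $|D^2\phi|\lesssim\phi/R^2$. The integrand is at most $C\psi(r^{-2}+R^{-2})\lesssim R/\rho$.
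    \item In the remaining case, $|v_*|\geq R$, $|v|\leq K|v_*|$, and $r\geq1$. The integrand is at most $C\psi$.
\end{itemize}
Consequently,
\begin{equation}\label{eq:N}
    N'+2\cD\lesssim RN+\cK .
\end{equation}

\medskip\noindent\textbf{Step 2: Fast scatterers.}
For $U\in\{R,2R,4R,\dots\}$, let $\cK_U$ be the part of $\cK$ with $U\leq|v_*|<2U$, and let $\rho_U=\int_{\{|v|\geq U\}}f\dd v$. Choose a cutoff $\chi_U(v)$ with bounded first and second derivatives, equal to $1$ for $|v|\leq2KU$ and supported in $\{|v|\leq4KU\}$. Put $g_U=\chi_U^2g$.

Fix $(t,x)$ and $v_*$, and let $\ell$ be the affine function associated with $g_U$. Only the spheres $\{|z|=r\}$ with $1\leq r\leq6KU$ are relevant. On them, the zone $\{|\ell|\leq U^{-9}\}$ has width at most $CU^{-4}$. Since $R$ is large, Lemma~\ref{lem:zone} applies to $u=\chi_U\sqrt\phi\,f^{p/2}$. We use $\psi\lesssim U^3/\rho$ for the terms in which the gradient falls on $\chi_U\sqrt\phi$. For the integral outside the zone, we use \eqref{eq:J1} and $\psi\lesssim U^2\rho^{-3/4}$. After integrating against $f_*\dd v_*\dd x$, we obtain
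\begin{equation}\label{eq:KU}
    \cK_U\lesssim U^{-8}\cD+U^{-5}N+U^{16}\int\rho_U^{1/4}J[g_U]^{1/4}\dd x .
\end{equation}

Next, we estimate the quantity $\sigma$ of Lemma~\ref{lem:serre} for $g_U$, with $4KU$ in place of $U$. Apply \eqref{eq:weak} with $\beta(s)=s^p$ and $\varphi=(1,v/4KU)\chi_U^2\phi$. This gives
\begin{equation*}
    \sigma\lesssim\cD+\iiint_{\{|v|\leq4KU\}}\psi\,(1+r^{-2})f_*\,g\dd v\dd v_*\dd x\lesssim\cD+U^3N+\cK .
\end{equation*}
Here we used $\psi\leq r^3/\rho$ when $r\leq10KU$. When $r>10KU$, we have $|v_*|\geq\max(R,|v|)$, so the pair is counted in $\cK$.

By \eqref{eq:tail}, $\|\rho_U^{1/4}\|_{L^4_{t,x}}\lesssim U^{-25}$. We integrate \eqref{eq:KU} in time and use H\"older's inequality and \eqref{eq:serre_crude}. The result is
\begin{equation*}
    \int_0^t\cK_U\lesssim U^{-4}\Big(\bar N(t)+\int_0^t\cD+\int_0^t\cK\Big).
\end{equation*}
Now sum over $U$. Since $R$ is large and $\int_0^t\cK$ is finite, the last term can be absorbed:
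\begin{equation}\label{eq:K_bound}
    \int_0^t\cK\lesssim R^{-4}\Big(\bar N(t)+\int_0^t\cD\Big).
\end{equation}

\medskip\noindent\textbf{Step 3: Conclusion.}
For large $R$, \eqref{eq:N} and \eqref{eq:K_bound} give $\bar N(t)\lesssim N(0)+R\int_0^tN$. Since $N(0)\lesssim R^K$, Gr\"onwall's inequality yields $N\leq e^{CR}$. As $\phi\geq1$, the proof is complete. \qed

\subsection{The pointwise bound: proof of Lemma~\ref{lem:Linfty}}

Let $P=2+\sup_t\norm{f(t)}_{L^q_n}$. We take $q$ and $n$ large enough, depending only on $m$, that the finitely many integrals of $f$ appearing below are bounded by powers of $P$ by H\"older's inequality.

\medskip\noindent\textbf{Step 1: The energy inequality.}
For a constant $\omega>0$ to be chosen, $F=e^{-\omega t}\vv^mf$ satisfies
\begin{equation*}
    \cT F=\Tr(AD^2F)-2m\,\frac{v}{\vv^2}\cdot A\nabla F+(\tilde c-\omega)F,\qquad\text{where }|\tilde c|\lesssim1+\rho .
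\end{equation*}
Fix a level $\lambda\geq\lambda_0:=1+\norm{\fin}_{L^\infty_m}+\norm{F}_{L^1_{t,x,v}}$, and let $u=(F-\lambda)_+$. Then $u(0)=0$ and $u^2\leq Fu$. Let $\varphi(v)$ be bounded, along with its first and second derivatives. As in \eqref{eq:weak},
\begin{equation}\label{eq:u2}
    \int\varphi\,\cT(u^2)\dd v=\int u^2(\cL\varphi-c\varphi)\dd v+2\int\varphi\Big[(\tilde c-\omega)Fu-2mu\,\frac v{\vv^2}\cdot A\nabla u-\nabla u\cdot A\nabla u\Big]\dd v .
\end{equation}
Taking $\varphi=1$ and using the Cauchy--Schwarz inequality and \eqref{eq:Abc}, we find
\begin{equation*}
    \frac{\rm d}{{\rm d}t}\iint u^2+\iint\nabla u\cdot A\nabla u\leq\iint\big(C(1+\rho)-2\omega\big)Fu .
\end{equation*}
Choose $\omega=C+\frac12$, so that the factor on the right is at most $C\rho\1_{\{\rho\geq1\}}-1$. With triple integrals taken over $[0,T']\times\T^3\times\R^3$, this gives
\begin{equation}\label{eq:E}
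    \cE:=\sup_t\iint u^2+\iiint\nabla u\cdot A\nabla u+\iiint(1+\rho)Fu\lesssim\iiint_{\{\rho\geq1\}}\rho Fu .
\end{equation}
Let $Y=Y(\lambda)$ be the measure of $\{(t,x,v):F>\lambda,\ \rho\geq1\}$. Our choice of $\lambda_0$ ensures that $Y\leq1$. If $Y=0$, then $u\equiv0$ by \eqref{eq:E}. We now assume that $Y>0$ and show that
\begin{equation}\label{eq:gain}
    \cE\lesssim P^CY^{11/10}.
\end{equation}

\medskip\noindent\textbf{Step 2: Ellipticity where the gas is dense.}
Let $\eps=10^{-3}$ and $U=Y^{-\eps}\geq1$. Define
\begin{equation*}
    H(t,x)=\int(\vv^2f+f^2)\dd v\qquad\text{and}\qquad\mathcal G=\{(t,x):\rho\geq1,\ H\leq U\}.
\end{equation*}
The part of the right side of \eqref{eq:E} on which $H>U$ or $|v|>U$ is at most
\begin{equation}\label{eq:bad}
    U^{-2/\eps}\iiint\rho F^2\big(H^{2/\eps}+|v|^{2/\eps}\big)\lesssim P^CY^2 .
\end{equation}

We claim that $A\gtrsim U^{-9}\Id$ when $(t,x)\in\mathcal G$ and $|v|\leq2U$. Fix a unit vector $\xi$. The mass of $f$ in $\{|v_*|\geq2U^{1/2}\}$ is at most $1/4$. By the Cauchy--Schwarz inequality, the mass in $\{|v_*|\leq2U^{1/2}\}$ within distance $\delta$ of the line $v+\R\xi$ is at most $C\delta U^{3/4}$. This is at most $1/4$ when $\delta$ is a small multiple of $U^{-3/4}$. The remaining velocities carry mass at least $1/2$ and satisfy $\delta\leq r\leq4U$. Since $\rho\leq U$, they also satisfy $\psi\gtrsim U^{-5}$ and $\xi\cdot\Pi\xi\geq\delta^2/r^2\gtrsim U^{-7/2}$. This proves the claim.

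\medskip\noindent\textbf{Step 3: A gain from the size of the support.}
Let $\tilde u=\chi(v/U)u$, where $\chi$ is smooth, equals $1$ on $B_1$, and is supported in $B_2$. By Step 2,
\begin{equation*}
    \int_{\mathcal G}\int|\nabla\tilde u|^2\lesssim U^9\cE .
\end{equation*}
By \eqref{eq:u2} with $\varphi=(1,v/2U)\chi(v/U)^2$, the quantity $\sigma$ of Lemma~\ref{lem:serre} for $\tilde u^2$ satisfies $\int_0^{T'}\sigma\lesssim\cE$. Hence \eqref{eq:serre_crude} gives $\|J[\tilde u^2]^{1/4}\|_{L^{4/3}}\lesssim U^{3/2}\cE$.

Let $h=Y^{1/17}$. Let $\mathcal G'$ be the set of $(t,x)\in\mathcal G$ at which $|\{v:u>0\}|\geq h^3$, so that $|\mathcal G'|\leq Yh^{-3}$. On $\mathcal G\setminus\mathcal G'$, the Sobolev inequality gives $\int\tilde u^2\dd v\lesssim h^2\int|\nabla\tilde u|^2\dd v$. On $\mathcal G'$, let $\ell$ be the affine function associated with $\tilde u^2$. The one-dimensional Poincar\'e inequality across the slab $\{|\ell|\leq2h\}$ and \eqref{eq:J1} give
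\begin{equation*}
    \int\tilde u^2\dd v\lesssim h^2\int|\nabla\tilde u|^2\dd v+h^{-3/2}J[\tilde u^2]^{1/4}.
\end{equation*}
Integrating over $\mathcal G$ and using H\"older's inequality on $\mathcal G'$, we obtain
\begin{equation}\label{eq:good}
    \int_{\mathcal G}\int_{B_U}u^2\lesssim U^9\big(h^2+h^{-9/4}Y^{1/4}\big)\cE\lesssim U^9Y^{2/17}\cE .
\end{equation}

\medskip\noindent\textbf{Step 4: Conclusion.}
We have $\rho\leq U$ on $\mathcal G$. Moreover, the $L^2$-norm of $F$ on a set of measure $Y$ is at most $CP^CY^{1/2-\eps}$. Combining \eqref{eq:E}, \eqref{eq:bad}, and \eqref{eq:good},
\begin{equation*}
    \cE\lesssim P^CY^2+P^C\,UY^{1/2-\eps}\big(U^9Y^{2/17}\cE\big)^{1/2}.
\end{equation*}
Since $1+\frac2{17}-13\eps>\frac{11}{10}$, this proves \eqref{eq:gain}. For $\lambda'>\lambda\geq\lambda_0$, it follows that
\begin{equation*}
    (\lambda'-\lambda)Y(\lambda')\leq\iiint Fu\leq\cE\lesssim P^CY(\lambda)^{11/10}.
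\end{equation*}
Stampacchia's iteration shows that $Y$ vanishes at a level $\lambda\leq\lambda_0+CP^C$. At that level $u\equiv0$, so $F\lesssim P^C$ everywhere. \qed

\section{Local Existence and Continuation: Theorem~\ref{thm:continuation}}\label{sec:continuation}

The argument follows the scheme developed for the frozen equation in \cite{CSS,HendersonSnelson,HST}. Those results do not cover our kernel, so we give the proof. When $\rho$ is bounded below, the kernels of $A$ and $c$ in \eqref{eq:coefficients} are bounded, as are all their derivatives in $\rho$. Derivatives in $v$ can be moved onto $f$. Thus every derivative of $A$ or $c$ is controlled by the $L^1_v$-norms of derivatives of $f$ of at most the same order, and the derivatives of top order appear linearly.

We use two linear estimates. Let $Q_s=(-s^2,0]\times B_{s^3}\times B_s$, and let $C^\nu$ denote the ordinary H\"older space.

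\begin{theorem}\label{thm:linear}
    Let $u$ be smooth in $Q_1$, and let $\tilde A$ be a symmetric matrix field with $\Lambda^{-1}\Id\leq\tilde A\leq\Lambda\Id$.
    \begin{enumerate}
        \item[\rm(i)] {\rm\cite{GIMV}} If $\cT u=\nabla\cdot(\tilde A\nabla u)+\tilde b\cdot\nabla u+S$ with $|\tilde b|\leq\Lambda$, then
        \begin{equation*}
            \norm{u}_{C^\nu(Q_{1/2})}\leq C\big(\norm{u}_{L^\infty(Q_1)}+\norm{S}_{L^\infty(Q_1)}\big),
        \end{equation*}
        where $\nu>0$ and $C$ depend only on $\Lambda$.
        \item[\rm(ii)] {\rm\cite{HendersonSnelson,ImbertMouhot}} If $\cT u=\Tr(\tilde AD^2u)+S$ and $\|\tilde A\|_{C^\nu(Q_1)}\leq\Lambda$ for some $\nu\in(0,1)$, then
        \begin{equation*}
            \norm{D^2u}_{C^{\nu/3}(Q_{1/2})}\leq C(\nu,\Lambda)\big(\norm{u}_{L^\infty(Q_1)}+\norm{S}_{C^\nu(Q_1)}\big).
        \end{equation*}
    \end{enumerate}
\end{theorem}

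\begin{proof}[Proof of Theorem~\ref{thm:continuation}]\leavevmode

\medskip\noindent\textbf{Step 1: Local existence and uniqueness.}
Let $\bar f\geq0$ be Schwartz, with mass density bounded below, and let $\bar A$ and $\bar c$ be its coefficients. Consider the linear problem
\begin{equation}\label{eq:linear}
    \cT f=\Tr(\bar AD^2f)+\bar cf,\qquad f(0)=\fin .
\end{equation}
For integers $s\geq6$ and $k\geq3$, we claim that
\begin{equation}\label{eq:energy}
    \frac{\rm d}{{\rm d}t}\norm{f}_{H^s_k}\leq C\Big(\norm{f}_{H^s_k}+\|\bar f\|_{H^s_3}\norm{f}_{H^6_k}\Big),
\end{equation}
where $C$ depends on $s$, $k$, $\|\bar f\|_{H^{s-1}_3}$, and the lower bound on the density of $\bar f$.

To see this, apply $\partial^\gamma$ with $|\gamma|\leq s$ and test against $\vv^{2k}\partial^\gamma f$. The commutator with $\cT$ has order $|\gamma|$. Consider the term in which $j$ derivatives fall on $\bar A$. If $j=0$, we integrate by parts twice and discard the dissipation. If $j=1$, the term has the form $\iint\vv^{2k}\,\partial\bar A_{il}\,\partial_{il}w\,\partial w$, where $w$ is a derivative of $f$ of order $|\gamma|-1$. We integrate by parts in $v_l$, use the symmetry of $\bar A$, and integrate $\partial$ by parts. In both cases the term is at most $C\|\bar A\|_{C^2}\norm{f}_{H^s_k}^2$. If $2\leq j\leq s-3$, we bound the derivative of $\bar A$ in $L^\infty$. If $j\geq s-2$, we bound it in $L^2_xL^\infty_v$ and bound the derivative of $f$ in weighted $L^\infty_xL^2_v$. The terms with $\bar c$ are treated in the same way. This proves \eqref{eq:energy}.

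These estimates are uniform under the addition of a small viscosity. Hence \eqref{eq:linear} has a unique Schwartz solution, which is nonnegative by the maximum principle. Iterate the map $\bar f\mapsto f$, starting from $\fin$. By \eqref{eq:energy} and the continuity equation, the iterates are bounded in $H^6_3$ and have densities bounded below. This holds on a time interval that depends only on $\norm{\fin}_{H^6_3}$ and $\min\rho(0)$. By induction on $s$, \eqref{eq:energy} bounds every $H^s_k$-norm on the same interval. The difference of two sets of coefficients is bounded in $L^2_xL^\infty_v$ by the $L^2_3$-norm of the difference of the densities. So the same energy estimate shows that the iterates converge in $L^2_3$, and that solutions are unique.

The solution is positive. Indeed, suppose that $\Tr A\leq a_0$ on $[0,t_0]$, and let $R_0>0$. Since $c\geq0$, comparison on $\{|v|\leq R_0\}$ gives
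\begin{equation}\label{eq:lower}
    f(t,x,v)\geq R_0^{-2}\Big(\min_{\T^3\times \overline{B}_{R_0}}\fin\Big)\big(R_0^2-|v|^2-2a_0t\big)\qquad\text{for }t\leq t_0,
\end{equation}
and $R_0$ is arbitrary. We thus obtain a maximal Schwartz solution. It can be continued past a finite $T_*$ if $\norm{f}_{H^6_3}$ and $1/\rho$ stay bounded.

\medskip\noindent\textbf{Step 2: Ellipticity.}
From now on, suppose that $T_*<\infty$ and that $\norm{f(t)}_{L^\infty_m}$ is bounded on $[0,T_*)$ for every $m$. All estimates below are uniform on $[0,T_*)$. By \eqref{eq:Abc} and \eqref{eq:lower}, we have $f\gtrsim\1_{\{|v|\leq1\}}$ and $\rho\asymp1$. Put $\varpi(v)=\vv^{-3}\log(2+|v|)$, and define a symmetric matrix $A_0(v)$ by
\begin{equation*}
    \xi\cdot A_0(v)\xi=\varpi(v)\big(|\xi|^2+|v\times\xi|^2\big).
\end{equation*}
We have $\xi\cdot A\xi=\int\psi r^{-2}|z\times\xi|^2f_*\dd v_*$ and $\psi r^{-2}\lesssim\brak{v_*}^4\varpi(v)$. Moreover, $\psi r^{-2}\asymp\varpi(v)$ when $|v_*|\leq1$ and $r$ is bounded away from zero. It follows that
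\begin{equation}\label{eq:ellipticity}
    A\asymp A_0(v)\qquad\text{and}\qquad|A_0(v)^{-1/2}b|\lesssim\varpi(v)^{1/2}\vv\lesssim1 .
\end{equation}
In addition, $A_0$ is bounded, and $A_0(v)\asymp A_0(v_0)$ when $|v-v_0|\lesssim1$.

\medskip\noindent\textbf{Step 3: Regularity for the linear equation.}
Call a function \emph{rapidly decaying} if its product with every power of $\vv$ is bounded. Let $\cX$ be the class of functions $u$ for which there is a $\nu>0$ such that $\vv^mu\in C^\nu([0,T_*)\times\T^3\times\R^3)$ for every $m$. Suppose that $u\in C^\infty([0,T_*);\cS)$ solves $\cT u=\Tr(AD^2u)+S$. We claim the following.
\begin{enumerate}
    \item[(a)] If $u$ and $S$ are rapidly decaying, then $u\in\cX$.
    \item[(b)] If, in addition, $S\in\cX$ and $A$ is H\"older continuous, then $D^2u\in\cX$.
\end{enumerate}
It is enough to work near points $(t_0,x_0,v_0)$ with $t_0\geq T_*/2$. Following \cite{CSS}, set $\Sigma=A_0(v_0)^{1/2}$ and change variables by
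\begin{equation*}
    (t,x,v)=(t_0+s,\ x_0+sv_0+\Sigma y,\ v_0+\Sigma w).
\end{equation*}
This map preserves $\cT$. It and its inverse have Lipschitz constants bounded by a power of $\brak{v_0}$. By \eqref{eq:ellipticity}, the transformed equation satisfies the hypotheses of Theorem~\ref{thm:linear}(i) on a cylinder of fixed size, uniformly in $v_0$. The rapid decay absorbs the polynomial losses, which proves (a). For (b), the transformed matrix has H\"older norm bounded by a power of $\brak{v_0}$. We rescale from a cylinder whose radius is a negative power of $\brak{v_0}$ and apply Theorem~\ref{thm:linear}(ii). The losses are again polynomial.

\medskip\noindent\textbf{Step 4: The bootstrap.}
We show by induction on $n$ that $\partial^\gamma f\in\cX$ and $D^2\partial^\gamma f\in\cX$ for all derivatives in $(x,v)$ of order $|\gamma|\leq n$. For $n=0$, (a) with $S=cf$ gives $f\in\cX$. Then $A$ and $c$ are H\"older continuous, and (b) applies.

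Now let $|\gamma|=n\geq1$. We have $\cT\partial^\gamma f=\Tr(AD^2\partial^\gamma f)+S_\gamma$, where
\begin{equation*}
    S_\gamma=\sum_{0\neq\gamma'\leq\gamma}\binom{\gamma}{\gamma'}\Tr\big(\partial^{\gamma'}A\,D^2\partial^{\gamma-\gamma'}f\big)+\partial^\gamma(cf)+[\cT,\partial^\gamma]f .
\end{equation*}
For $m\geq4$, the induction hypothesis gives
\begin{equation*}
    \norm{S_\gamma(t)}_{L^\infty_m}\leq C_m\Big(1+\max_{|\gamma'|=n}\|\partial^{\gamma'}f(t)\|_{L^\infty_m}\Big).
\end{equation*}
The maximum principle for $\vv^m\partial^\gamma f$ and Gr\"onwall's inequality show that all derivatives of order $n$ are rapidly decaying. By (a), they belong to $\cX$. Hence $S_\gamma\in\cX$, and (b) completes the induction.

In particular, $\norm{f}_{H^6_3}$ is bounded on $[0,T_*)$, and so is $1/\rho$ by Step 2. By Step 1, this contradicts the maximality of $T_*$.
\end{proof}

\end{document}
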